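\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\ho}{\hat\omega}

\begin{document}
\title[Heat kernel on K\"ahler-Ricci solitons]
{Heat kernel on K\"ahler-Ricci solitons\\ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J35; Secondary 53C55, 53E30, 32W20.}
\keywords{K\"ahler-Ricci soliton, heat kernel, Harnack inequality, Liouville
theorem, harmonic function of polynomial growth, complex Monge-Amp\`ere equation.}

\begin{abstract}
We prove volume doubling and the Poincar\'e inequality on every complete steady
or shrinking gradient K\"ahler-Ricci soliton, with constants depending only on
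the dimension. The parabolic Harnack inequality and two-sided Gaussian bounds
for the ordinary heat kernel follow. Nothing is assumed about the curvature, the
potential or collapsing. As applications, we show that positive harmonic
functions on a steady K\"ahler-Ricci soliton are constant, that the harmonic
functions of a given polynomial growth form a finite dimensional space, and that
the Green's function satisfies the Li-Yau estimate. Doubling, Poincar\'e and
Harnack inequalities also hold at time $t$ of any compact K\"ahler-Ricci flow,
on scales up to a dimensional multiple of $\sqrt t$.
\end{abstract}
\maketitle

\section{Introduction}

Function theory is well understood on complete manifolds with nonnegative Ricci
curvature. Yau \cite{Yau1} proved that positive harmonic functions are constant,
Li and Yau \cite{LY} obtained two-sided Gaussian bounds for the heat kernel, and
Colding and Minicozzi \cite{CM} confirmed Yau's conjecture that the harmonic
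functions of a given polynomial growth form a finite dimensional space. The
first two results were proved with the Bochner formula. Grigor'yan \cite{Gr} and
Saloff-Coste \cite{SC1} found a second route to them, through the De
Giorgi-Nash-Moser theory, which needs only volume doubling and the Poincar\'e
inequality.

We study the same questions on K\"ahler-Ricci solitons. Let $(M,g)$ be a
complete connected K\"ahler manifold of complex dimension $m$. It is a gradient
K\"ahler-Ricci soliton if
\begin{equation}\label{sol}
\Ric+\nabla^2f=\lambda g
\end{equation}
for a smooth function $f$ and a constant $\lambda$. The soliton is steady when
$\lambda=0$ and shrinking when $\lambda>0$. We write $dv$ for the Riemannian
measure, $B_x(r)$ for a geodesic ball, $V_x(r)$ for its volume, and $H(x,y,t)$
for the minimal heat kernel of the ordinary Laplacian $\Delta$. For $d\geq0$,
let $\mathcal H^d(M)$ be the space of functions $u$ with $\Delta u=0$ and
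$|u|\leq C_u(1+\mathrm{dist}(o,\cdot))^d$, where $o$ is a fixed point.

Equation \eqref{sol} gives a good Bochner formula for the drift Laplacian
$\Delta_f=\Delta-\nabla f\cdot\nabla$, and bounded solutions of $\Delta_fu=0$
are constant by a theorem of Brighton \cite{Br}. It gives no sign for the Ricci
curvature, and the Liouville problem and Yau's dimension problem for $\Delta$
are much harder. Munteanu and Sesum \cite{MS} showed that harmonic functions of
finite energy are constant on steady solitons and on shrinking K\"ahler
solitons. Holomorphic functions were studied by Munteanu and Wang \cite{MW}, and
pluriharmonic functions, under integrability assumptions, by Zhao \cite{Zh}. On
shrinking solitons, $\mathcal H^d(M)$ is finite dimensional if the scalar
curvature decays quadratically \cite{WW} or is constant \cite{MO}. Very recently
Ou, Song and Wu \cite{OSW} solved both problems for shrinking K\"ahler solitons.
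Their proof uses the properness of $f$ and the Fano fibration of Sun and Zhang
\cite{SZ}. Neither is available on a general steady soliton. To our knowledge,
both problems have been open in the steady K\"ahler case, the first one even for
bounded functions.

In this paper we solve them by proving that the Li-Yau bounds hold on all these
solitons.

\begin{theorem}\label{Theat}
Let $(M,g,f)$ be a complete steady or shrinking gradient K\"ahler-Ricci soliton
of complex dimension $m$. There is a constant $C=C(m)$ such that
\[
\frac{1}{CV_x(\sqrt t)}\exp\left(-\frac{Cd^2(x,y)}{t}\right)\leq H(x,y,t)\leq
\frac{C}{V_x(\sqrt t)}\exp\left(-\frac{d^2(x,y)}{Ct}\right)
\]
for all $x,y\in M$ and $t>0$.
\end{theorem}

These bounds are equivalent to a scale invariant Harnack inequality. For
$x\in M$, $r>0$ and $s\in\mathbb R$, put $Q=B_x(r)\times(s-r^2,s)$ and
\[
Q_-=B_x(\tfrac r2)\times(s-\tfrac34r^2,s-\tfrac12r^2),\qquad
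Q_+=B_x(\tfrac r2)\times(s-\tfrac14r^2,s).
\]

\begin{theorem}\label{THar}
On a soliton as in Theorem \ref{Theat}, every positive solution of
$\partial_tu=\Delta u$ in $Q$ satisfies
\begin{equation}\label{PHI}
\sup_{Q_-}u\leq C(m)\inf_{Q_+}u.
\end{equation}
\end{theorem}

Both theorems come from the following geometric statement, whose proof takes up
most of the paper.

\begin{theorem}\label{Tmain}
There are constants $D=D(m)$ and $C=C(m)$ such that, on a soliton as in Theorem
\ref{Theat},
\begin{gather}
V_x(2r)\leq D\,V_x(r),\label{VD}\\
\inf_{c\in\mathbb R}\int_{B_x(r)}|u-c|^2dv\leq Cr^2\int_{B_x(r)}|\nabla u|^2dv
\label{PI}
\end{gather}
for all $x\in M$, $r>0$ and $u\in C^\infty(M)$.
\end{theorem}

The main feature of the soliton used in the proof is that $g$ is the final
metric of a long K\"ahler-Ricci flow. We therefore also get a result for compact
flows.

\begin{theorem}\label{Tflow}
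Let $g(t)$, $0\leq t\leq t_0$, be a K\"ahler-Ricci flow $\partial_tg=-2\Ric$ on
a compact manifold of complex dimension $m$. There is $\delta=\delta(m)>0$ such
that the fixed metric $g(t_0)$ satisfies \eqref{PHI}, \eqref{VD} and \eqref{PI}
for $0<r\leq\delta\sqrt{t_0}$, with constants depending only on $m$.
\end{theorem}

For the normalized flow on a Fano manifold, isoperimetric and Poincar\'e
inequalities were proved by Tian and Zhang \cite{TZ}. Ricci flows with bounded
scalar curvature were treated by Bamler and Zhang \cite{BZ}. Guo, Phong, Song
and Sturm \cite{GPSS} obtained global Sobolev inequalities and heat kernel upper
bounds without curvature bounds, with constants that depend on background data.
Theorem \ref{Tflow} is local and scale invariant, and its constants do not
depend on the manifold, the initial metric or the time left before a
singularity.

Our first application is the Liouville theorem.

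\begin{theorem}\label{TLio}
On a complete steady or shrinking gradient K\"ahler-Ricci soliton, every
positive harmonic function is constant. Moreover, there is $\alpha=\alpha(m)>0$
such that $\mathcal H^\alpha(M)$ contains only constants.
\end{theorem}

The second is the finite dimensionality.

\begin{theorem}\label{Tdim}
There are constants $C$ and $N$, depending only on $m$, such that on every
complete steady or shrinking gradient K\"ahler-Ricci soliton
\[
\dim\mathcal H^d(M)\leq Cd^N\qquad\text{for all }d\geq1.
\]
\end{theorem}

For shrinking solitons, the first assertion of Theorem \ref{TLio} is
\cite[Theorem 1.1]{OSW}, and \cite[Theorem 1.2]{OSW} gives the bound of Theorem
\ref{Tdim} with $C$ and $N$ depending on the soliton. The last application
concerns the minimal Green's function $G(x,y)=\int_0^\infty H(x,y,t)dt$.

\begin{theorem}\label{TGreen}
A complete steady or shrinking gradient K\"ahler-Ricci soliton is nonparabolic
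if and only if $\int_1^\infty V_o(\sqrt t)^{-1}dt<\infty$. In that case, for
$r=d(x,y)>0$ and with $C=C(m)$,
\[
C^{-1}\int_{r^2}^\infty\frac{dt}{V_x(\sqrt t)}\leq G(x,y)\leq
C\int_{r^2}^\infty\frac{dt}{V_x(\sqrt t)}.
\]
\end{theorem}

\begin{remark}
Our exponent is $N=\log_2D$, and we do not obtain the Euclidean value $2m-1$.
The K\"ahler condition is used throughout, and we prove nothing about
non-K\"ahler solitons.
\end{remark}

The proof of Theorem \ref{Tmain} has two parts. Plurisubharmonicity does not
depend on the metric, so the heat kernel of the Ricci flow gives a mean value
inequality for $\omega$-plurisubharmonic functions. We show that the averaging
measures are concentrated on balls of the final metric. Then we prove that on
any complete K\"ahler manifold a bounded function of small energy is close to an
$\omega$-plurisubharmonic one. This transfers the information to arbitrary
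functions.

The use of an auxiliary complex Monge-Amp\`ere equation to estimate the
Laplacian is due to Guo, Phong and Sturm \cite{GPS}; see also \cite{GPSS,GT}.
Our auxiliary equation is the one with which Berman \cite{Be} approximates
envelopes. The idea of comparing two K\"ahler forms through their midpoint, and
inequality \eqref{hardy} below, are taken from \cite[Section 5]{OSW}.

Section \ref{S2} contains the mean value inequality, and Section \ref{S3} the
Monge-Amp\`ere estimates. They are combined in Section \ref{S4} to give
\eqref{VD} and \eqref{PI}. The Harnack inequality and the heat kernel bounds are
deduced in Section \ref{S5}. Harmonic functions are treated in Section \ref{S6},
and the Green's function in Section \ref{S7}.

\section{Mean value inequality for plurisubharmonic functions}\label{S2}

Let $\omega$ be the K\"ahler form, so that $dv=\omega^m/m!$. We use
$dd^c=2\sqrt{-1}\partial\bar\partial$ and $\tr_\omega\omega=m$. Then
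$\Delta u=\tr_\omega dd^cu$ and $|\nabla u|^2=\tr_\omega(du\wedge d^cu)$. The
scalar curvature is denoted by $S$. The letters $c$ and $C$ stand for positive
constants depending only on $m$. We treat two cases together:
\begin{itemize}
\item[(I)] $(M,g,f)$ is a complete soliton with $\lambda\geq0$, and $T=\infty$;
\item[(II)] $g=g(t_0)$ is as in Theorem \ref{Tflow}, and $T=t_0/2$.
\end{itemize}
Let $\mathcal P$ be the set of uniform limits of functions
$\psi\in C_0^\infty(M)$ with $\omega+dd^c\psi\geq0$.

\begin{proposition}\label{Pmean}
For $x\in M$ and $0<s<T$ there are probability measures $\nu_{x,s}$ on $M$ such
that, for all $x,y\in M$, all $\psi\in\mathcal P$ and all continuous
$w:M\to[0,1]$,
\begin{gather}
\psi(x)\leq\int\psi\,d\nu_{x,s}+2ms,\label{mean}\\
\Big(\int w\,d\nu_{x,s}\Big)^2\leq e^{d^2(x,y)/2s}\int w\,d\nu_{y,s},
\label{wang}\\
\int d(x,\cdot)\,d\nu_{x,s}\leq6m\sqrt s.\label{conc}
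\end{gather}
All distances here are those of $g$.
\end{proposition}

We recall some facts about case (I). One has $S\geq0$ by \cite{Ch}, and
\begin{equation}\label{ident}
\Delta f=2m\lambda-S,\qquad S+|\nabla f|^2-2\lambda f=\mathrm{const}.
\end{equation}
If $\lambda=0$, then $S$ and $|\nabla f|$ are bounded, and
$\log V_x(r)=O(\sqrt r)$ as $r\to\infty$ by \cite{MS}. If $\lambda>0$, then $f$
grows quadratically and $V_x(r)=O(r^{2m})$ by \cite{CZ}. Thus $\nabla f$ is a
complete vector field, and in both cases (I) and (II)
\begin{equation}\label{subexp}
\lim_{r\to\infty}r^{-1}\log V_x(r)=0.
\end{equation}
In case (I), let $d\mu=e^{-f}dv$ and $P_t=e^{t\Delta_f}$, and let $Y_t$ be the
diffusion generated by $\Delta_f$. By \eqref{sol}, this diffusion does not
explode and $|\nabla P_t\varphi|\leq P_t|\nabla\varphi|$ for
$\varphi\in C_0^\infty(M)$; see \cite[Chapter 3]{BGL}.

In each case we now define a backward K\"ahler-Ricci flow
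\[
\partial_\tau g_\tau=2\Ric(g_\tau),\qquad g_0=g,\qquad0\leq\tau<T,
\]
and a nonexplosive diffusion $X_\tau$ generated by the Laplacians $\Delta_\tau$
of $g_\tau$. In case (II) we take $g_\tau=g(t_0-\tau)$ and the associated
diffusion. In case (I), let $\Phi_t$ be the flow of $-\nabla f$. It is
holomorphic, because $\nabla^2f$ is of type $(1,1)$. We put
\[
\tau=\int_0^te^{2\lambda t'}dt',\qquad g_\tau=(1+2\lambda\tau)\Phi_t^*g,\qquad
X_\tau=\Phi_{-t}(Y_t).
\]
The flow equation follows from \eqref{sol}. The generator of $X_\tau$ is
$\Delta_\tau$, since $d\tau/dt=1+2\lambda\tau$ and
$(\partial_t+\Delta_f)(w\circ\Phi_{-t})=\Delta(w\circ\Phi_{-t})$. In both cases
\begin{equation}\label{Slow}
S_\tau\geq-m/T,
\end{equation}
where in case (II) we use the standard bound $S(g(t))\geq-m/t$.

Define $\nu_{x,\tau}$ to be the law of $X_\tau$ when $X_0=x$. This is the
conjugate heat kernel measure of the flow. The next lemma controls the final
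metric in terms of the earlier ones. The identity \eqref{theta} behind it is
familiar from the study of finite time singularities; see for instance
\cite{Zz}.

\begin{lemma}\label{Ltrace}
For $x\in M$ and $0<s<T$,
\[
\int_0^s\int_M\tr_{\omega_\tau}\omega\;d\nu_{x,\tau}\,d\tau\leq2ms.
\]
\end{lemma}

\begin{proof}
Let $\Ric(\omega_\tau)$ be the Ricci form. We have
$\partial_\tau\omega_\tau=2\Ric(\omega_\tau)$ and
$\partial_\tau\log\omega_\tau^m=S_\tau$. Hence
$\partial^2_\tau\omega_\tau=-dd^cS_\tau$, and Taylor's formula gives
\[
\omega=\omega_\tau-2\tau\Ric(\omega_\tau)-dd^c\Theta,\qquad
\Theta(\cdot,\tau)=\int_0^\tau\tau'S_{\tau'}\,d\tau'.
\]
The trace of $2\tau\Ric(\omega_\tau)$ with respect to $\omega_\tau$ is
$\tau S_\tau=\partial_\tau\Theta$. Therefore
\begin{equation}\label{theta}
(\partial_\tau+\Delta_\tau)\Theta=m-\tr_{\omega_\tau}\omega.
\end{equation}
By \eqref{Slow}, $\Theta\geq-ms/2$ for $\tau\leq s$. Let $\sigma$ be the minimum
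of $s$ and the exit time of $X$ from a large ball. Dynkin's formula gives
\[
\mathbb E\int_0^\sigma\tr_{\omega_\tau}\omega\,(X_\tau)\,d\tau
=m\,\mathbb E\sigma-\mathbb E\,\Theta(X_\sigma,\sigma)\leq2ms.
\]
Now let the ball exhaust $M$ and use monotone convergence.
\end{proof}

The second ingredient is Perelman's bound for the Fisher information
\cite[Section 1]{Pe}. Since a soliton may have unbounded curvature, we include a
proof that does not require any curvature bound.

\begin{lemma}\label{Lfisher}
Let $\nu_0=\varphi_0^2\,dv$ be a probability measure with
$\varphi_0\in C_0^\infty(M)$, and write
$\nu_\tau=\int\nu_{x,\tau}\,d\nu_0(x)=K_\tau\,dv_\tau$. Then
\[
\int_M\frac{|\nabla K_\tau|^2_{g_\tau}}{K_\tau}\,dv_\tau\leq\frac{2m}\tau,
\qquad0<\tau<T.
\]
\end{lemma}

\begin{proof}
In case (II), the quantity
$\mathcal F=\int(|\nabla K_\tau|^2/K_\tau+S_\tau K_\tau)dv_\tau$ satisfies
$\math}cal F'\leq-\mathcal F^2/m$ by Perelman's formula. Hence
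$\mathcal F\leq m/\tau$, and the lemma follows from \eqref{Slow}.

In case (I), write $\nu_0=\varphi^2d\mu$, $p=P_t\varphi^2$ and
$q=|\nabla p|^2/p$. The gradient bound for $P_t$ and the Cauchy-Schwarz
inequality give $q\leq4P_t|\nabla\varphi|^2$. So $q$ is bounded and
$I(t)=\int q\,d\mu$ is finite. By the Bochner formula for $\Delta_f$,
\[
\Gamma:=(\Delta_f-\partial_t)q=2p|\nabla^2\log p|^2+2\lambda q\geq0.
\]
We apply Dynkin's formula on large balls and pass to the limit, using that $q$
is bounded and $\Gamma\geq0$. For $0<t_1<t_2$ this gives
\[
q(\cdot,t_2)+\int_{t_1}^{t_2}P_{t_2-t}\Gamma(\cdot,t)\,dt=P_{t_2-t_1}q(\cdot,t_1).
\]
Integrating against the invariant measure $\mu$, we see that $I$ is locally
absolutely continuous and that, for almost every $t$,
\begin{equation}\label{Iprime}
I'=-2\int|\nabla^2\log p|^2p\,d\mu-2\lambda I.
\end{equation}

Put $K=pe^{-f}$ and $W=\int\langle\nabla K,\nabla\log p\rangle dv$. The
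functions $K|\nabla f|^2$ and $K\Delta f$ are integrable. Indeed, by
\eqref{ident}, $|\nabla f|^2$ and $\Delta f$ are bounded if $\lambda=0$, and
they are $O(1+|f|)$ if $\lambda>0$, while $p$ is bounded. On a complete
manifold, an integrable vector field with integrable divergence has total
divergence zero \cite{Ga}. Applied to $K\nabla f$, this gives
$\int\langle\nabla K,\nabla f\rangle dv=-\int K\Delta f\,dv$. Using
$\log p=\log K+f$, we obtain two expressions for $W$:
\begin{equation}\label{W}
W=\int\frac{|\nabla K|^2}Kdv+\int SK\,dv-2m\lambda
=I+\int(\Delta_ff)\,p\,d\mu.
\end{equation}
Applied to $K\nabla\log p$, the same theorem gives $W=-\int K\Delta\log p\,dv$
for almost every $t$. Hence $W^2\leq2m\int|\nabla^2\log p|^2p\,d\mu$.

By \eqref{ident}, $\Delta_ff=\mathrm{const}-2\lambda f$. This function is
constant if $\lambda=0$, and is an $L^2(\mu)$ eigenfunction of $-\Delta_f$ with
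eigenvalue $2\lambda$ if $\lambda>0$. So the last integral in \eqref{W} is a
constant multiple of $e^{-2\lambda t}$, and \eqref{Iprime} yields
\[
W'\leq-W^2/m-2\lambda W.
\]
Integration gives $W\leq m/\tau$. By \eqref{W} and $S\geq0$,
\[
\int\frac{|\nabla K|^2}Kdv\leq\frac m\tau+2m\lambda=(1+2\lambda\tau)\frac m\tau.
\]
Since $\nu_\tau=\Phi_t^*(K\,dv)$ and $g_\tau=(1+2\lambda\tau)\Phi_t^*g$, the
integral in the lemma is at most $m/\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pmean}]
If $\psi\in C_0^\infty(M)$ and $\omega+dd^c\psi\geq0$, then
$\Delta_\tau\psi\geq-\tr_{\omega_\tau}\omega$. So \eqref{mean} follows from
Dynkin's formula and Lemma \ref{Ltrace}, and it passes to uniform limits.

In case (I), F.-Y. Wang's Harnack inequality \cite{Wa} states that
\[
(P_tw)^2(x)\leq P_t(w^2)(y)\,e^{d^2(x,y)/2\tau}
\]
for bounded $w\geq0$, with $t$ and $\tau$ related as above. Applied to
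$w\circ\Phi_{-t}$, it gives \eqref{wang}. In case (II), the function
$u(x)=\int w\,d\nu_{x,s}$ is the value at time $t_0$ of the solution of the heat
equation along the flow with initial value $w$ at time $t_0-s$. If
$w\not\equiv0$, Q. S. Zhang's estimate \cite{Zq} gives
$s|\nabla\log u|^2\leq-\log u$. Thus $\sqrt{-\log u}$ has Lipschitz constant
$1/(2\sqrt s)$, which implies \eqref{wang}.

To prove \eqref{conc}, take $w\in C_0^\infty(M)$ with $|\nabla w|_g\leq1$. Then
$|\nabla w|^2_{g_\tau}\leq\tr_{\omega_\tau}\omega$. For $\nu_\tau$ as in Lemma
\ref{Lfisher},
\[
\Big|\frac d{d\tau}\int w\,d\nu_\tau\Big|
=\Big|\int\langle\nabla w,\nabla K_\tau\rangle_{g_\tau}dv_\tau\Big|
\leq\Big(\int\tr_{\omega_\tau}\omega\;d\nu_\tau\Big)^{1/2}
\Big(\frac{2m}\tau\Big)^{1/2}.
\]
By Lemma \ref{Ltrace} and the Cauchy-Schwarz inequality, the integral of the
right side over $[2^{-j-1}s,2^{-j}s]$ is at most $2m(2^{-j}s\log2)^{1/2}$.
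Summing over $j\geq0$, we get
\[
\Big|\int w\,d\nu_s-\int w\,d\nu_0\Big|\leq6m\sqrt s.
\]
Let $\nu_0$ concentrate at $x$. The resulting inequality extends by smoothing to
$w=(\ell-d(x,\cdot))_+$. It then reads
$\int\min\{d(x,\cdot),\ell\}d\nu_{x,s}\leq6m\sqrt s$, and we let
$\ell\to\infty$.
\end{proof}

\section{Estimates for a complex Monge-Amp\`ere equation}\label{S3}

In this section $(M,\omega)$ is any complete connected K\"ahler manifold with
$m\geq2$. If $M$ is compact we put $\Omega=M$. Otherwise $\Omega$ is a bounded
domain with smooth boundary. Given $a,b>0$ and a smooth function $h:M\to[0,a]$,
we consider
\begin{equation}\label{MA}
\omega_\psi^m=F\omega^m,\qquad F=e^{(\psi-h)/b},\qquad
\omega_\psi:=\omega+dd^c\psi>0,\qquad\psi|_{\partial\Omega}=0.
\end{equation}

\begin{lemma}\label{Lexist}
Problem \eqref{MA} has a solution $\psi\in C^\infty(\overline\Omega)$. Its
extension by zero belongs to $\mathcal P$, and
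\begin{equation}\label{basic}
0\leq\psi\leq a,\qquad\psi\leq h+bC_h,\qquad\Delta\psi\geq(\psi-h)/b
\end{equation}
in $\Omega$, where $C_h$ depends on $h$, $\Omega$ and $\omega$, but not on $b$.
\end{lemma}

\begin{proof}
For $\Omega=M$, existence is the theorem of Aubin and Yau \cite{Au,Yau2}.
Otherwise we use the theorem of Guan and Li \cite[Theorem 1.1]{GL}. It says
that, on a compact K\"ahler manifold with smooth boundary, the Dirichlet problem
for $\omega_\psi^m=F(x,\psi)\omega^m$ with $F$ smooth and positive has a
solution smooth up to the boundary with $\omega_\psi>0$, provided that there is
a smooth subsolution $\underline\psi$ with $\omega_{\underline\psi}>0$ and the
given boundary values. No convexity of the boundary is required. Here
$\underline\psi=0$ is a subsolution, because $h\geq0$.

At an interior minimum of $\psi$ we have $F\geq1$, and at an interior maximum
$F\leq1$. Hence $0\leq\psi\leq a$. At an interior maximum of $\psi-h$ we have
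$0<\omega_\psi\leq\omega+dd^ch$, which bounds $F$ there independently of $b$.
This gives the second inequality. If $\lambda_i$ are the eigenvalues of
$\omega_\psi$ with respect to $\omega$, then
\begin{equation}\label{deficit}
\Delta\psi=\log F+\mathcal D,\qquad
\mathcal D=\sum_i(\lambda_i-1-\log\lambda_i)\geq0,
\end{equation}
which gives the third.

Finally, let $\theta$ be smooth and convex, with $\theta=0$ on
$(-\infty,\epsilon]$, $0\leq\theta'\leq1$, and $|\theta(t)-t|\leq2\epsilon$ for
$t\geq0$. Then $\theta(\psi)\in C_0^\infty(M)$ and
$dd^c\theta(\psi)\geq\theta'(\psi)dd^c\psi\geq-\omega$. So $\psi\in\mathcal P$.
\end{proof}

We have no pointwise control of $\omega_\psi$. We work instead with the midpoint
metric
\[
\ho=\omega+\beta,\qquad\beta=\tfrac12dd^c\psi,\qquad d\hat v=\ho^m/m!=A\,dv.
\]
Since $\omega=\ho-\beta$ and $\omega_\psi=\ho+\beta$ are positive, the
eigenvalues $\kappa_i=(\lambda_i-1)/(\lambda_i+1)$ of $\beta$ with respect to
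$\ho$ lie in $(-1,1)$. We write $|\beta|^2=\sum\kappa_i^2$. Every wedge product
of the forms $\omega,\omega_\psi,\ho,\beta$ is closed and has $\ho$-norm at most
$C$. Moreover
\[
dv\leq2^md\hat v,\qquad F\,dv\leq2^md\hat v,\qquad
|\nabla\varphi|^2_{\ho}\leq2|\nabla\varphi|^2.
\]

Fix $x\in M$ and write $B(\rho)=B_x(\rho)$ and $V(\rho)=V_x(\rho)$. These always
refer to $\omega$, and all balls that occur below are assumed to have closure in
$\Omega$. Given $R>0$, a \emph{cutoff for $B(\rho)$} is a Lipschitz function
$0\leq\varphi\leq1$ which equals $1$ on $B(\rho)$, vanishes outside $B(\rho+R)$
and satisfies $|\nabla\varphi|\leq1/R$.

The next lemma includes a version of the Chern-Levine-Nirenberg inequality
\cite{CLN} that needs only Lipschitz cutoffs.

\begin{lemma}\label{LCLN}
For every Lipschitz function $\varphi$ with compact support in $\Omega$,
\begin{equation}\label{swap}
\int\varphi^2d\hat v\leq C\int\varphi^2dv+Ca\int|\nabla\varphi|^2_{\ho}\,d\hat v.
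\end{equation}
Moreover, for $\rho,R>0$,
\begin{gather}
\int_{B(\rho)}d\hat v\leq C(1+a/R^2)^m\,V(\rho+R),\label{CLN}\\
\int_{B(\rho)}|\nabla\psi|^2_{\ho}\,d\hat v\leq Ca\,V(\rho+2R)\qquad
\text{if }R^2\geq a.\label{CLN2}
\end{gather}
\end{lemma}

\begin{proof}
Let $T_j=\ho^j\wedge\omega^{m-1-j}$ for $0\leq j\leq m-1$, and let
$z=2a-\psi\in[a,2a]$. Integration by parts and the Cauchy-Schwarz inequality
give
\[
\int\frac{\varphi^2}z\,dd^c\psi\wedge T_j
=\int d\Big(\frac{\varphi^2}z\Big)\wedge d^cz\wedge T_j
\leq\int d\varphi\wedge d^c\varphi\wedge T_j.
\]
As $dd^c\psi=2\ho-2\omega$, we obtain
\begin{equation}\label{hardy}
\int\varphi^2\,\ho\wedge T_j\leq2\int\varphi^2\,\omega\wedge T_j
+a\int d\varphi\wedge d^c\varphi\wedge T_j.
\end{equation}
Using this for $j=m-1,\dots,0$, together with $\omega\leq2\ho$, gives
\eqref{swap}.

Next, $d\varphi\wedge d^c\varphi\leq|\nabla\varphi|^2\omega$. So \eqref{hardy},
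for a cutoff of width $R/m$, gives
\[
\int_{B(\rho)}\ho^{j+1}\wedge\omega^{m-j-1}\leq
\Big(2+\frac{m^2a}{R^2}\Big)\int_{B(\rho+R/m)}\ho^j\wedge\omega^{m-j}.
\]
After $m$ steps we get \eqref{CLN}.

Finally, $|\Delta_{\ho}\psi|=2|\sum\kappa_i|\leq2m$. Integrating
$\varphi^2\psi\Delta_{\ho}\psi$ by parts, we find
\[
\int\varphi^2|\nabla\psi|^2_{\ho}\,d\hat v\leq4ma\int\varphi^2d\hat v
+4a^2\int|\nabla\varphi|^2_{\ho}\,d\hat v.
\]
For a cutoff $\varphi$, this and \eqref{CLN} give \eqref{CLN2}.
\end{proof}

The following estimate will be used for volume doubling, with $b\to0$.

\begin{proposition}\label{Pdip}
There is $L_1=L_1(m)\geq1$ with the following property. Suppose that $h=a$
outside $B(2r)$, that $R\geq\max\{r,L_1\sqrt a\}$, and that
$\overline{B((k+2)R)}\subset\Omega$ for an integer $k\geq1$. Then
\[
\int_{B(R)}\Big(1-\frac\psi a\Big)^2dv\leq C\Big(1+\frac a{r^2}\Big)^mV(3r)
+C2^{-k}V((k+2)R)+C\frac ba\Vol(\Omega).
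\]
\end{proposition}

\begin{proof}
Put $w=a-\psi\in[0,a]$ and $\Xi=\sum_{j=0}^{m-1}\omega_\psi^j\wedge\omega^{m-1-j}$.
The binomial formula shows that $\ho^{m-1}\leq\Xi\leq2^{m-1}\ho^{m-1}$. For a
cutoff $\varphi$ for $B(\rho)$,
\begin{align*}
\int\varphi^2w\,(\omega_\psi^m-\omega^m)
&=\int\varphi^2d\psi\wedge d^c\psi\wedge\Xi
-2\int\varphi w\,d\varphi\wedge d^c\psi\wedge\Xi\\
&\geq\frac12\int\varphi^2d\psi\wedge d^c\psi\wedge\Xi
-2\int w^2d\varphi\wedge d^c\varphi\wedge\Xi.
\end{align*}
Hence
\[
\int\varphi^2w\,dv+c\int\varphi^2|\nabla\psi|^2_{\ho}\,d\hat v
\leq\int_\Omega wF\,dv+\frac C{R^2}\int_{B(\rho+R)}w^2d\hat v.
\]
Apply \eqref{swap} to $\varphi w$, and use $w^2\leq aw$ and the last inequality.
For $J(\rho)=\int_{B(\rho)}w^2d\hat v$ we get
\[
J(\rho)\leq Ca\int_\Omega wF\,dv+\frac{Ca}{R^2}J(\rho+R).
\]
Choose $L_1$ so that the last coefficient is at most $1/2$. Iterating $k$ times
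and using \eqref{CLN}, we obtain
\[
J(R)\leq Ca\int_\Omega wF\,dv+C2^{-k}a^2V((k+2)R).
\]
Outside $B(2r)$ we have $wF=we^{-w/b}\leq b$. By \eqref{CLN}, the integral of
$wF$ over $B(2r)$ is at most $Ca(1+a/r^2)^mV(3r)$. Dividing by $a^2$ completes
the proof.
\end{proof}

We now prove the approximation result that leads to the Poincar\'e inequality.

\begin{proposition}\label{Papprox}
There is $L=L(m)\geq1$ with the following property. Let $a>0$, $R=L\sqrt a$, let
$k\geq1$ be an integer, and let $\chi:M\to[0,1]$ be smooth. Put $\chi_1=\chi$
and $\chi_2=1-\chi$. Then there are nonnegative $\psi_1,\psi_2\in\mathcal P$
such that $\psi_1+\psi_2\leq a$ on $M$ and, for $i=1,2$,
\begin{equation}\label{approx}
\int_{B(R)}\Big|\frac{\psi_i}a-\chi_i\Big|^2dv
\leq Ca\int_{B(6kR)}|\nabla\chi|^2dv+C2^{-k}V(6kR).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\Omega\supset\overline{B(6kR)}$, and let $\psi_i$ solve \eqref{MA} with
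$h=a\chi_i$ and $b=La$. By \eqref{basic},
$\Delta(\psi_1+\psi_2)\geq(\psi_1+\psi_2-a)/b$. The maximum principle gives
$\psi_1+\psi_2\leq a$.

We drop the index $i$ and put $u=\psi-h$. Then $|u|\leq a$ and
$|\log F|=|u|/b\leq1$. Define
\begin{alignat*}{2}
U(\rho)&=\int_{B(\rho)}u^2dv,&\qquad Z(\rho)&=\int_{B(\rho)}|\beta|^2d\hat v,\\
E(\rho)&=\int_{B(\rho)}|\nabla\psi|^2dv,&\qquad
\hat E(\rho)&=\int_{B(\rho)}|\nabla\psi|^2_{\ho}\,d\hat v,
\end{alignat*}
and $E_h=\int_{B(6kR)}|\nabla h|^2dv$. Let $\varphi$ be a cutoff for $B(\rho)$,
where $\rho+R\leq6kR$. Until $L$ is chosen in Step 4, the constants do not
depend on $L$.

\emph{Step 1: the estimate of $Z$.} We have $1=A\prod(1-\kappa_i)$ and
$F=A\prod(1+\kappa_i)$. Therefore
\[
\sqrt F=A\prod_i(1-\kappa_i^2)^{1/2}\leq A\Big(1-\frac{|\beta|^2}{2m}\Big),
\]
and so
\begin{equation}\label{gap}
2A-1-F=2(A-\sqrt F)-(\sqrt F-1)^2\geq\frac{A|\beta|^2}m-\frac{Cu^2}{b^2}.
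\end{equation}
On the other hand,
\[
(2A-1-F)\omega^m=2\ho^m-(\ho-\beta)^m-(\ho+\beta)^m=\beta^2\wedge\Xi_1,
\]
where $\Xi_1$ is a polynomial in $\ho$ and $\beta$. Since
$\beta=\frac12dd^c\psi$, integration by parts gives
\[
\int\varphi^2\beta^2\wedge\Xi_1
=-\int\varphi\,d\varphi\wedge d^c\psi\wedge\beta\wedge\Xi_1
\leq C\int\varphi|\beta|\,|\nabla\varphi|_{\ho}|\nabla\psi|_{\ho}\,d\hat v.
\]
Combining this with \eqref{gap} and Young's inequality, we get
\begin{equation}\label{e1}
Z(\rho)\leq\frac C{b^2}U(\rho+R)+\frac C{R^2}\hat E(\rho+R).
\end{equation}

\emph{Step 2: the estimate of $\hat E$.} Write
$\ho^{m-1}-\omega^{m-1}=\beta\wedge\Xi_2$, where $\Xi_2$ is a polynomial in
$\ho$ and $\omega$. Then
\begin{align*}
\int\varphi^2d\psi\wedge d^c\psi\wedge\beta\wedge\Xi_2
&=-2\int\varphi^2\psi\,\beta^2\wedge\Xi_2
-2\int\varphi\psi\,d\varphi\wedge d^c\psi\wedge\beta\wedge\Xi_2\\
&\leq Ca\int\big(\varphi^2|\beta|^2
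+|\nabla\varphi|^2_{\ho}|\nabla\psi|^2_{\ho}\big)d\hat v.
\end{align*}
The left side equals
$(m-1)!\big(\int\varphi^2|\nabla\psi|_{\ho}^2\,d\hat v-\int\varphi^2|\nabla\psi|^2dv\big)$.
Hence
\begin{equation}\label{e2}
\hat E(\rho)\leq E(\rho+R)+CaZ(\rho+R)+\frac{Ca}{R^2}\hat E(\rho+R).
\end{equation}

\emph{Step 3: the estimate of $U$ and $E$.} We claim that the function
$\mathcal D$ in \eqref{deficit} satisfies $\mathcal D\leq CA|\beta|^2$. Note
that $A=2^{-m}\prod(1+\lambda_i)$. If all $|\kappa_i|\leq1/2$, then all
$\lambda_i\in[1/3,3]$, and the claim follows from Taylor's formula. Otherwise
$|\beta|^2\geq1/4$, and $\log F\geq-1$ gives
$\mathcal D\leq\sum\lambda_i\leq2^mA$. This proves the claim.

Multiply $\Delta\psi=u/b+\mathcal D$ by $\varphi^2u$ and integrate by parts:
\[
\int\varphi^2\Big(\frac{u^2}b+|\nabla\psi|^2\Big)dv
=\int\big(\varphi^2\langle\nabla h,\nabla\psi\rangle
-2\varphi u\langle\nabla\varphi,\nabla\psi\rangle-\varphi^2u\mathcal D\big)dv.
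\]
By the claim, the bound $|u|\leq a$ and Young's inequality,
\begin{equation}\label{e3}
\frac{U(\rho)}b+E(\rho)\leq2E_h+\frac8{R^2}U(\rho+R)+CaZ(\rho+R).
\end{equation}

\emph{Step 4: iteration.} Put $J=U/b+\hat E$, and recall that $a/b=b/R^2=1/L$.
From \eqref{e1}, \eqref{e3} and \eqref{e2}, in this order, we get
\begin{align*}
aZ(\rho)&\leq CL^{-1}J(\rho+R),\\
U(\rho)/b+E(\rho)&\leq2E_h+CL^{-1}J(\rho+2R),\\
J(\rho)&\leq4E_h+CL^{-1}J(\rho+3R),
\end{align*}
as long as the radii do not exceed $6kR$. Fix $L$ so that the last coefficient
is at most $1/2$. After $k$ iterations,
\[
J(R)\leq8E_h+2^{-k}J((3k+1)R)\leq8E_h+C2^{-k}a\,V(6kR),
\]
where we used $u^2/b\leq a$ and \eqref{CLN2}. Since $U(R)\leq La\,J(R)$ and
$|\nabla h|=a|\nabla\chi|$, this is \eqref{approx}.
\end{proof}

\section{Volume doubling and Poincar\'e inequality}\label{S4}

We return to cases (I) and (II). When $m=1$, \eqref{Slow} is a lower bound for
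the Gauss curvature, and the results of this section follow from the
Bishop-Gromov theorem and Buser's inequality \cite{Bu}. So we assume $m\geq2$.

\begin{proposition}\label{PVD}
There is $D=D(m)$ such that \eqref{VD} holds for all $x\in M$ and $0<r<\sqrt T$.
\end{proposition}

\begin{proof}
It suffices to show that $V_x(6r)\leq CV_x(3r)$ for $r<\sqrt T$. Put
\[
s=\frac{r^2}{144m^2},\qquad\theta=\frac1{16}e^{-18r^2/s},\qquad
a=\frac{4ms}\theta,\qquad R=\max\{6r,L_1\sqrt a\}.
\]
The numbers $\theta$, $a/r^2$ and $R/r$ depend only on $m$. Choose a smooth
$h:M\to[0,a]$ with $h=0$ on $B_x(r)$ and $h=a$ outside $B_x(2r)$. Fix $k$ and a
domain $\Omega\supset\overline{B_x((k+2)R)}$, and let $\psi\in\mathcal P$ be
given by Lemma \ref{Lexist}. For small $b$ we have $\psi\leq a/2$ on $B_x(r)$,
by \eqref{basic}.

Let $w=1-\psi/a$. By \eqref{conc}, $\nu_{x,s}(B_x(r))\geq1/2$, so that
$\int w\,d\nu_{x,s}\geq1/4$. For $y\in B_x(6r)$, \eqref{wang} then gives
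$\int w\,d\nu_{y,s}\geq\theta$. By \eqref{mean},
\[
w(y)\geq\theta-\frac{2ms}a=\frac\theta2\qquad\text{for all }y\in B_x(6r).
\]
We insert this into Proposition \ref{Pdip} and let $b\to0$. The result is
\[
V_x(6r)\leq CV_x(3r)+C2^{-k}V_x((k+2)R).
\]
By \eqref{subexp}, the last term tends to zero as $k\to\infty$.
\end{proof}

We may take $D\geq2$. With $N=\log_2D$, it follows that
\begin{equation}\label{poly}
V_x(R)\leq D(R/r)^NV_x(r),\qquad0<r\leq R<\sqrt T.
\end{equation}

\begin{lemma}\label{LDG}
There is $\Lambda=\Lambda(m)\geq1$ with the following property. Let
$\Lambda r<\sqrt T$, $u\in C^\infty(M)$ and $\ell_0<\ell_1$. Suppose that each
of the sets $\{u\leq\ell_0\}\cap B_x(r)$ and $\{u\geq\ell_1\}\cap B_x(r)$ has
volume at least $V_x(r)/(2D^2)$. Then
\[
(\ell_1-\ell_0)^2\leq\frac{Cr^2}{V_x(\Lambda r)}\int_{B_x(\Lambda r)}|\nabla u|^2dv.
\]
\end{lemma}

\begin{proof}
Choose a smooth $\chi:M\to[0,1]$ which equals $0$ on $\{u\leq\ell_0\}$, equals
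$1$ on $\{u\geq\ell_1\}$, and satisfies
$|\nabla\chi|\leq2|\nabla u|/(\ell_1-\ell_0)$. Apply Proposition \ref{Papprox}
with $a=100mr^2$ and an integer $k$ to be chosen. Then $R=10L\sqrt m\,r$.

We claim that for $i=1$ or $i=2$ we have $\psi_i/a<49/50$ on all of $B_x(r)$.
Otherwise there are $y_1,y_2\in B_x(r)$ with $\psi_i(y_i)/a\geq49/50$. Take
$s=r^2$. By \eqref{mean}, $\int(\psi_i/a)\,d\nu_{y_i,s}\geq24/25$. Since
$\psi_1+\psi_2\leq a$, this implies $\int(\psi_1/a)\,d\nu_{y_2,s}\leq1/25$. Now
\eqref{wang} gives $(24/25)^2\leq e^2/25$, which is false.

For the index $i$ in the claim, $|\psi_i/a-\chi_i|\geq1/50$ on a subset of
$B_x(r)$ of volume at least $V_x(r)/(2D^2)$. If $6kR<\sqrt T$, then
\eqref{approx} and \eqref{poly} give
\[
V_x(r)\leq Cr^2\int_{B_x(6kR)}|\nabla\chi|^2dv+C2^{-k}k^NV_x(r).
\]
Fix $k=k(m)$ so that the last term is at most $V_x(r)/2$, and put
$\Lambda=6kR/r$. The lemma follows from one more use of \eqref{poly}.
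\end{proof}

The passage from this lemma to the Poincar\'e inequality is by standard
telescoping and truncation arguments; compare \cite{HK}.

\begin{proposition}\label{PPI}
There is $\delta=\delta(m)>0$ such that \eqref{PI} holds for all $x\in M$,
$u\in C^\infty(M)$ and $0<r<\delta\sqrt T$.
\end{proposition}

\begin{proof}
We take $\delta$ so small that all radii below, including those in the covering
arguments, are less than $\sqrt T$. For a ball $B$, let $u_B$ denote a median of
$u$ on $B$. If two balls $B',B''\subset B_y(\rho)$ both have volume at least
$D^{-2}V_y(\rho)$, then Lemma \ref{LDG} gives
\begin{equation}\label{med}
|u_{B'}-u_{B''}|^2\leq\frac{C\rho^2}{V_y(\Lambda\rho)}
\int_{B_y(\Lambda\rho)}|\nabla u|^2dv.
\end{equation}
Let $B=B_x(r)$, $B^*=B_x(3\Lambda r)$ and $y\in B$. We apply \eqref{med} to the
pair $B,B_y(2r)$, and then to the pairs $B_y(2^{1-j}r),B_y(2^{-j}r)$ for
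$j\geq0$. The medians converge to $u(y)$, so
\[
|u(y)-u_B|^2\leq Cr^2\sup_{0<\rho\leq2\Lambda r}\frac1{V_y(\rho)}
\int_{B_y(\rho)}|\nabla u|^2dv.
\]
All these balls lie in $B^*$. By volume doubling and the Vitali covering lemma,
\begin{equation}\label{weak}
\Vol\{y\in B:|u(y)-u_B|>\ell\}\leq\frac{Cr^2}{\ell^2}\int_{B^*}|\nabla u|^2dv,
\qquad\ell>0.
\end{equation}

We may assume that $u_B=0$. Fix a smooth $\theta:\mathbb R\to[0,1]$ with
$\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. For $j\in\mathbb Z$,
the functions $\theta(\pm2^{-j}u)$ have median $0$ on $B$. Applying \eqref{weak}
to them, we get
\[
4^j\,\Vol\big(B\cap\{|u|\geq2^{j+1}\}\big)\leq
Cr^2\int_{B^*\cap\{2^j<|u|<2^{j+1}\}}|\nabla u|^2dv.
\]
The sum over $j$ gives $\int_Bu^2dv\leq Cr^2\int_{B^*}|\nabla u|^2dv$. Under
volume doubling, this weak Poincar\'e inequality implies \eqref{PI} by Jerison's
covering argument; see \cite{Je} and \cite[Section 5.3]{SC2}.
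\end{proof}

\begin{proof}[Proof of Theorem \ref{Tmain}]
This is case (I) of Propositions \ref{PVD} and \ref{PPI}, in which $T=\infty$.
\end{proof}

\section{Harnack inequality and Gaussian bounds}\label{S5}

We use the theorem of Grigor'yan \cite{Gr} and Saloff-Coste \cite{SC1} in the
following form; see also \cite[Chapter 5]{SC2}.

\begin{theorem}\label{GSC}
Suppose that a complete Riemannian manifold satisfies \eqref{VD} and \eqref{PI}
for all radii less than $r_0\in(0,\infty]$. Then \eqref{PHI} holds for these
radii, and so does the mean value inequality
\begin{equation}\label{MV}
u^2(x)\leq\frac{C}{V_x(r)}\int_{B_x(r)}u^2dv
\end{equation}
for functions $u$ harmonic on $B_x(r)$. If $r_0=\infty$, the heat kernel
satisfies the two-sided bounds of Theorem \ref{Theat}. All constants depend only
on those in \eqref{VD} and \eqref{PI}.
\end{theorem}

\begin{proof}[Proof of Theorems \ref{Theat}, \ref{THar} and \ref{Tflow}]
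By Propositions \ref{PVD} and \ref{PPI}, Theorem \ref{GSC} applies with
constants depending only on $m$. We have $r_0=\infty$ in case (I), and
$r_0=c\sqrt{t_0}$ in case (II).
\end{proof}

\section{Liouville theorem and dimension estimate}\label{S6}

\begin{proof}[Proof of Theorem \ref{TLio}]
By Theorem \ref{THar}, a nonnegative harmonic function $u$ on $B_o(2r)$
satisfies $\sup_{B_o(r)}u\leq C\inf_{B_o(r)}u$. If $u$ is positive and harmonic
on $M$, we apply this to $u-\inf_Mu$ and let $r\to\infty$. It follows that $u$
is constant.

For any harmonic $u$, the same inequality for $u-\inf_{B_o(2r)}u$ and
$\sup_{B_o(2r)}u-u$ gives
\[
\operatorname*{osc}_{B_o(r)}u\leq\gamma\operatorname*{osc}_{B_o(2r)}u,\qquad
\gamma=\gamma(m)<1.
\]
If $2^\alpha\gamma<1$, iteration shows that every $u\in\mathcal H^\alpha(M)$ is
constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tdim}]
We follow P. Li's argument \cite{Li}. Let $\mathcal K\subset\mathcal H^d(M)$ be
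a subspace of finite dimension $k$, and put $\theta=1+1/d$. For large $\rho$,
the form $A_\rho(u,w)=\int_{B_o(\rho)}uw\,dv$ is an inner product on
$\mathcal K$. By \eqref{poly}, its determinant in a fixed basis is
$O(\rho^{k(2d+N)})$. Hence there is a large $\rho$ with
$\det A_{\theta\rho}\leq\theta^{k(2d+N+1)}\det A_\rho$. Let $u_1,\dots,u_k$ be
orthonormal for $A_{\theta\rho}$. By the arithmetic-geometric mean inequality,
\[
\sum_i\int_{B_o(\rho)}u_i^2dv\geq k\,\theta^{-(2d+N+1)}\geq ke^{-N-3}.
\]
For $y\in B_o(\rho)$, the sum $\sum u_i^2(y)$ is the maximum of $u^2(y)$ over
all $u\in\mathcal K$ with $A_{\theta\rho}(u,u)=1$. So \eqref{MV} and
\eqref{poly} give
\[
\sum_iu_i^2(y)\leq\frac C{V_y(\rho/d)}\leq\frac{Cd^N}{V_y(2\rho)}
\leq\frac{Cd^N}{V_o(\rho)}.
\]
Integrating over $B_o(\rho)$, we conclude that $k\leq Cd^N$.
\end{proof}

\section{Green's function estimate}\label{S7}

\begin{proof}[Proof of Theorem \ref{TGreen}]
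As in \cite{LY}, we integrate the heat kernel bounds. Let $r=d(x,y)>0$. For
$t\geq r^2$, Theorem \ref{Theat} shows that $H(x,y,t)$ is comparable to
$V_x(\sqrt t)^{-1}$. For the remaining times, \eqref{poly} and \eqref{VD} give
\[
\int_0^{r^2}H(x,y,t)\,dt
\leq\frac C{V_x(r)}\int_0^{r^2}\Big(\frac{r}{\sqrt t}\Big)^Ne^{-r^2/Ct}dt
\leq\frac{Cr^2}{V_x(r)}\leq C\int_{r^2}^{4r^2}\frac{dt}{V_x(\sqrt t)}.
\]
This proves the two-sided estimate, whether or not the integrals are finite. The
manifold is nonparabolic exactly when $G$ is finite off the diagonal, so the
criterion follows.
\end{proof}

\end{document}
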